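\documentclass[oneside,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{quoted}{Theorem}
\newtheorem*{CH}{Cobordism Hypothesis}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\cP}{\mathcal{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Bord}{\mathbb{B}ord}
\newcommand{\PBord}{\mathbb{PB}ord}

\begin{document}

\title[Topological four-manifolds and the Cobordism Hypothesis]{On topological four-manifolds, instantons of small energy and the Cobordism Hypothesis}
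\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that topological $4$-manifolds cannot be assembled from smooth pieces and finitely many further building blocks, even if every block may be used any number of times. The proof rests on a relaxed form of the anti-self-duality equation, whose solutions satisfy an energy estimate independent of the number of blocks.

We deduce that for every $n\geq 4$ the framed bordism $(\infty,n)$-category of topological manifolds has no finite presentation, not even relative to the smooth one. Lurie raised the problem of finding a Cobordism Hypothesis for topological manifolds in these dimensions. Our result shows that no classification by finitely many generators and relations exists.

As a second application, we show that no finite set of knots generates all topologically slice knots under smooth concordance, connected sums and satellite operations with slice patterns.
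\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A smooth manifold can be cut into handles, and any two ways of doing so are related by a short list of moves. John Baez and James Dolan \cite{BD} proposed that this finiteness should classify extended topological field theories.

\begin{CH}[Baez--Dolan]
Evaluation at a point identifies the space of symmetric monoidal functors from the smooth framed bordism $(\infty,n)$-category to $\mathbb{M}$ with the space of fully dualizable objects of $\mathbb{M}$.
\end{CH}

Jacob Lurie gave a detailed sketch of a proof in \cite{Lur}. In dimension two, Piotr Pstr\k{a}gowski \cite{Pst}, building on the work of Christopher Schommer-Pries \cite{SP}, gave a proof which makes the finiteness explicit. He showed that full dualizability is equivalent to a finite list of cells subject to a finite list of equations, and that the same lists present the framed bordism bicategory.

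It is natural to ask how much of this depends on smoothness. Below dimension four, smooth and topological manifolds are interchangeable. Lurie observes in \cite[Remark 2.4.30]{Lur} that the framed piecewise linear bordism category agrees with the smooth one in every dimension. He then records that no analogue of the Cobordism Hypothesis is known for \emph{topological} manifolds when $n\geq 4$.

The visible obstacle is that a topological $4$-manifold has a handle decomposition only if it is smoothable, and non-smoothable $4$-manifolds occur as $4$-morphisms for every $n\geq4$. This shows that handles are not enough. It leaves open the possibility that a longer list would do, one containing for instance a few of Freedman's contractible manifolds, or a few Casson towers with flat discs removed. Such a list is hard to exclude, because a composite may use each generator arbitrarily often and in any position. The aim of this paper is to exclude every finite list.

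Let $\cP$ be a set of compact topological $4$-manifolds, which we call \emph{blocks}. We say that a compact topological $4$-manifold is \emph{$\cP$-smooth} if it becomes smoothable after the removal of finitely many disjoint copies of blocks. There is no restriction on the number of copies, on their embeddings, or on the homology, fundamental groups and boundaries of the blocks.

\begin{thmA}[No finite set of blocks suffices, Theorem \ref{thm:blocks}]
Let $\cP$ be a finite set of compact topological $4$-manifolds. For all sufficiently large $m$, the Brieskorn sphere $\Sigma(2,3,6m-1)$ bounds no $\cP$-smooth manifold with the $\Z/2$-homology of a point. In particular, some compact contractible topological $4$-manifold is not $\cP$-smooth.
\end{thmA}

When all the blocks are homology balls, this is a statement about homology cobordism, and it follows from the work of Furuta \cite{Fur}, which builds on that of Fintushel and Stern \cite{FS}. The principle that instantons of small energy cannot escape through a fixed $3$-manifold has since been developed by Hedden--Kirk \cite{HK}, Daemi \cite{Dae} and Nozaki--Sato--Taniguchi \cite{NST}. In those results the boundary components are homology spheres or rational homology spheres. The boundary of a general block is not of this kind, and carries positive-dimensional families of reducible flat connections. We therefore do not cut along it.

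Instead, we make each block smoothable by adding a simply connected summand. This destroys the definiteness on which the argument of Fintushel and Stern depends. We compensate by allowing the self-dual curvature to range over a finite-dimensional space of forms supported in the new summands. Relaxing the equation by a finite-dimensional space goes back to Taubes \cite{Tau}. The new point is a choice of this space for which every summand contributes \emph{positively} to the Chern--Weil integral. The resulting estimates do not deteriorate as the number of blocks grows.

Passing to branched covers gives a statement about knots.

\begin{thmB}[Topologically slice knots, Theorem \ref{thm:knots}]
Given finitely many topologically slice knots, there is a topologically slice knot which cannot be obtained from them and the unknot by smooth concordances, mirror images, reversals, connected sums and satellite operations with smoothly slice patterns.
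\end{thmB}

Without satellite operations this is a theorem of Endo \cite{End}, and we use the same family of pretzel knots. Our main application is to field theories.

\begin{thmC}[There is no finite Cobordism Hypothesis for topological manifolds, Theorem \ref{thm:CH}]
Let $n\geq4$ and let $\Bord_n^{Top}$ be the framed bordism $(\infty,n)$-category of topological manifolds. Then $\Bord_n^{Top}$ has no finite presentation as a symmetric monoidal $(\infty,n)$-category, and it cannot be obtained from the smooth framed bordism category by attaching finitely many cells. Moreover, the functor
\[ \mathbb{M}\longmapsto \operatorname{Map}^{\otimes}(\Bord_n^{Top},\mathbb{M}) \]
does not preserve filtered colimits.
\end{thmC}

Thus no finite structure, in the style of the coherent fully dual pairs of \cite{Pst}, classifies these field theories. The theorem concerns arbitrary targets, and a classification may still exist for special ones. For example, Gomez Lopez and Kupers \cite{GK} have computed the homotopy type of the topological cobordism category in dimensions other than four, which governs invertible theories. None of our proofs uses the smooth Cobordism Hypothesis.

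\subsection*{Description of specific chapters}

Chapter 1 introduces $\cP$-smooth manifolds and replaces them by smooth manifolds whose homology is carried by copies of finitely many simply connected open pieces. Chapter 2 defines the relaxed equation on one such piece and proves the local energy inequality. Chapter 3 studies the resulting moduli space and proves Theorems A and B. Chapter 4 proves Theorem C and lists some open problems.

\subsection*{Notation and terminology}

A \emph{$\Z/2$-homology ball} is a compact $4$-manifold with the $\Z/2$-homology of a point. It is orientable and rationally acyclic, and its first homology has odd order.

For pairwise coprime integers $a_1,a_2,a_3\geq2$ we write $\Sigma(a_1,a_2,a_3)$ for the Brieskorn homology sphere, and we put $a=a_1a_2a_3$. There are unique integers $\beta$ and $0<\beta_i<a_i$ with
\[ \frac{\beta_1}{a_1}+\frac{\beta_2}{a_2}+\frac{\beta_3}{a_3}=\beta-\frac1a. \]
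We call the sphere \textbf{admissible} if $\beta=2$. The spheres $\Sigma(2,3,6m-1)$ are admissible, with $(\beta_i)=(1,2,5m-1)$. So are the spheres $\Sigma(2k+1,4k+1,4k+3)$, with $(\beta_i)=(1,4k,4k+2)$.

We work with $SO(3)$-bundles $E$, with adjoint bundle $\g_E$. Connections are of Sobolev class $L^6_1$, and trivializations and gauge transformations are of class $L^6_2$. In dimension four these are respectively continuous and $C^1$. We write $\|\cdot\|_U$ for the $L^2$-norm over $U$, and call $\|F_A\|_U^2$ the \emph{energy} of $A$ over $U$. The norm on $\mathfrak{so}(3)$ gives length one to a rotation of unit angular speed. On a closed oriented $4$-orbifold $X$ the Chern--Weil formula then reads
\begin{equation}\label{eq:CW}
\|F_A^-\|_X^2-\|F_A^+\|_X^2=-4\pi^2p_1(E).
\end{equation}

\subsection*{Results from the literature}

We use the following four results, together with the standard Fredholm theory and slice theorem for connections \cite[Chapter 4]{DK}.

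\begin{quoted}[Three-manifolds, \cite{Ham,Mun}]
Every compact topological $3$-manifold is smoothable. Locally flat surfaces in it are isotopic to smooth ones, and homeomorphisms between smooth compact $3$-manifolds are isotopic to diffeomorphisms.
\end{quoted}

\begin{quoted}[Freedman--Quinn, \cite{Fre}, {\cite[\S\S 8.6, 9.3, 10.1, 10.2]{FQ}}]
Every homology $3$-sphere bounds a contractible topological $4$-manifold. A compact connected topological $4$-manifold with vanishing Kirby--Siebenmann invariant becomes smoothable after connected sum with sufficiently many copies of $S^2\times S^2$. This invariant is additive under connected sum, and is nonzero on some closed simply connected manifold.
\end{quoted}

\begin{quoted}[Uhlenbeck, \cite{Uhl}, {\cite[\S\S 2.3, 4.4]{DK}}]
On a sufficiently small geodesic ball, a connection with energy below a universal constant has a trivialization in which its connection form $\alpha$ satisfies $d^*\alpha=0$, $*\alpha|_{\partial}=0$ and $\|\alpha\|_{L^2_1}\leq C\|F\|_{L^2}$. This trivialization is unique up to a constant.

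For a sequence of anti-self-dual connections of bounded energy, the energy densities of a subsequence converge to a smooth density plus finitely many point masses, each a multiple of $16\pi^2$.
\end{quoted}

\begin{quoted}[Fintushel--Stern \cite{FS}, Neumann--Zagier \cite{NZ}]
The mapping cylinder $Z$ of the Seifert fibration of $\Sigma=\Sigma(a_1,a_2,a_3)$ is an orbifold with boundary $\Sigma$ and three isolated singular points, of orders $a_1,a_2,a_3$. Its nonsingular part has vanishing first homology. The group $H^2(Z;\Q)$ is spanned by the Euler class $e_0$ of an orbifold $SO(2)$-bundle $L_0$, which is trivial near $\Sigma$, and $Z$ can be oriented so that $e_0^2=-1/a$.

Let $V$ be a compact connected smooth $4$-manifold with $b_1(V)=0$ such that $X=Z\cup_\Sigma V$ is closed and oriented. Extend $L_0$ trivially over $V$. For every connection $A$ on $L_0\oplus\R$, the operator $d_A^*\oplus d_A^+$ has index
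\[ 2\beta-3-3b^+(V). \]
\end{quoted}

The index is computed in \cite{FS} for definite $V$, with the opposite orientation convention, and is identified with $2\beta-3$ in \cite{NZ}. The bundle is trivial over $V$, so the general formula follows by excision.

\section{Building blocks for topological four-manifolds}

In this chapter we make precise what it means to build a manifold from a set of blocks. We then exchange the blocks for smooth pieces, at the price of some additional homology whose position we control.

\subsection{Smoothness relative to a set of blocks}

\begin{defin}
Let $\cP$ be a set of compact topological $4$-manifolds. A compact topological $4$-manifold $W$ is \textbf{$\cP$-smooth} if its interior contains finitely many disjoint submanifolds with bicollared boundaries, each homeomorphic to a member of $\cP$, such that the complement of their interiors is smoothable.
\end{defin}

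\begin{lem}\label{lem:gluing}
Members of $\cP$ are $\cP$-smooth, and so are products of compact $3$-manifolds with an interval. The class of $\cP$-smooth manifolds is closed under disjoint unions. It is also closed under gluing two manifolds along compact codimension zero submanifolds of their boundaries, when these submanifolds have locally flat boundary.
\end{lem}

\begin{proof}
Products are smoothable because $3$-manifolds are. Removing from $P$ a slightly shrunken copy of itself leaves a collar, which is such a product. The claim about disjoint unions is clear.

For gluing, choose smoothings of the two complements of blocks. After an isotopy, the two gluing regions are smooth submanifolds and the gluing map is a diffeomorphism. These isotopies can be absorbed in collars disjoint from the blocks, so they do not change the glued manifold. After rounding corners, the union of the two complements is smooth.
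\end{proof}

\subsection{Stabilization}

\begin{defin}
A \textbf{core} is an oriented smooth Riemannian $4$-manifold $O$ which is homeomorphic to the complement of a point in a closed simply connected topological manifold with $b^+>0$. The metric need not be complete.
\end{defin}

\begin{prop}\label{prop:stabilize}
For every finite set of blocks $\cP$ there is a finite list of cores with the following property. For every oriented $\cP$-smooth $\Z/2$-homology ball $W$, there is a compact connected oriented smooth Riemannian manifold $V$ such that
\begin{enumerate}
\item $\partial V\cong\partial W$ and $H_1(V;\Z)\cong H_1(W;\Z)$,
\item the interior of $V$ contains disjoint open sets $O_1,\dots,O_s$, each isometric, preserving orientation, to a core from the list, and $\bigoplus_jH_2(O_j;\Q)\to H_2(V;\Q)$ is an isomorphism.
\end{enumerate}
\end{prop}

\begin{proof}
Replace the blocks by their components. Discard those which are closed or nonorientable, as they cannot lie in $W$, and list each remaining block once with each orientation.

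For each oriented block $P$, the theorem of Freedman--Quinn gives a closed simply connected $N$ with $b^+(N)>0$ such that $P\# N$ is smoothable. Fix a smoothing and a Riemannian metric on $P\#N$. The complement in $N$ of the closed ball used for the connected sum is an open subset $O\subseteq P\#N$, whose closure is compact and lies in the interior. With the induced structures, $O$ is a core. These cores form our list.

Given $W$, remove its blocks and smooth the complement. In place of each copy of $P$, glue in the smooth manifold $P\#N$ by a diffeomorphism isotopic to the original identification of boundaries. The result $V$ is smooth. It is homeomorphic to the connected sum of $W$ with the manifolds $N$, which gives the statements about homology. The chosen metrics extend from the closures of the cores to all of $V$.
\end{proof}

The number $s$ is not bounded in terms of $\cP$. From now on, it is essential that no constant depends on it.

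\section{The relaxed equation on a core}

This chapter is local. We fix a core $O$ and attach to every nearly trivial connection a space of $2$-forms of dimension $3b^+(O)$. We then show that if the self-dual curvature is the self-dual part of one of these forms, it is strictly dominated by the anti-self-dual curvature. The letter $C$ denotes constants which depend only on $O$ and on the choices made in the next section.

\subsection{Small connections}

As $O$ is simply connected, every class in $H_2(O;\Z)$ is represented by an immersed sphere. Choose $b^+(O)$ immersed spheres whose classes span a maximal positive definite subspace of $H_2(O;\R)$. Let $D$ be the boundary connected sum of their normal disc bundles. Joining the spheres by arcs gives an orientation-preserving immersion
\[ \iota\colon D\to O. \]
We give $D$ the induced metric. We use $D$, and not its image, because $D$ is simply connected.

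Let $H$ be the real vector space spanned by Thom forms of the disc bundles, one for each. Its elements are closed $2$-forms with compact support in the interior of $D$. For $\tau\in H$ let $\omega_\tau=\iota_*\tau$ be the form on $O$ obtained by summing over the sheets of $\iota$. The forms $\omega_\tau$ are closed, and they are Poincar\'e dual to the classes in our positive subspace. Therefore
\begin{equation}\label{eq:positive}
\int_O\omega_\tau\wedge\omega_\tau>0\quad\text{for }\tau\neq0.
\end{equation}

Choose also closed compactly supported forms $\sigma_1,\dots,\sigma_l$ dual to a basis of $H_2(O;\Z)$. Choose a compact connected smooth $4$-dimensional submanifold $K\subseteq O$ whose interior contains $\iota(D)$ and the supports of the $\sigma_i$. Finally, choose a point $y\in D$ and put $x=\iota(y)$.

\begin{defin}
A connection $A$ on a bundle $E$ over $O$ is \textbf{$\delta$-small} if $E|_K$ has a trivialization in which $A=d+\alpha_0$ with $\|\alpha_0\|_{L^6_1(K)}<\delta$.
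\end{defin}

This condition is open and gauge invariant.

\begin{lem}[Coulomb trivializations]\label{lem:coulomb}
Let $\delta$ be sufficiently small and let $A$ be $\delta$-small. Then $\iota^*E$ has a trivialization in which $\iota^*A=d+\alpha$ with
\[ d^*\alpha=0,\qquad *\alpha|_{\partial D}=0,\qquad \|\alpha\|_{L^6_1(D)}\leq C\delta. \]
A trivialization with these properties is unique up to a constant element of $SO(3)$, and locally it can be chosen to depend smoothly on $A$. It can be chosen within $C\delta$, in the uniform norm, of the trivialization pulled back from $K$. Moreover,
\begin{equation}\label{eq:linear}
\|\alpha\|_{D}\leq C\|F_A\|_K.
\end{equation}
\end{lem}

\begin{proof}
Start from $\iota^*\alpha_0$ and look for a gauge transformation $\exp\xi$, where $\xi\in L^6_2(D)$ has mean zero. The linearization of the two conditions at $\xi=0$, $\alpha_0=0$ is the Neumann problem for the Laplacian, which is invertible on such $\xi$. The implicit function theorem gives existence, smooth dependence and the bound $\|\xi\|_{L^6_2}\leq C\delta$, compare \cite[Theorem F]{Weh}.

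Suppose $u\colon D\to SO(3)$ relates two solutions $\alpha,\alpha'$, so that $du=u\alpha-\alpha'u$. Then $*du$ vanishes on $\partial D$. Since $\alpha$ and $\alpha'$ are coclosed, $|d^*du|\leq C(|\alpha|+|\alpha'|)|du|$. Pair $d^*du$ with $u-\bar u$, where $\bar u$ is the mean of the matrix-valued function $u$. The Poincar\'e inequality gives $\|du\|_D^2\leq C\delta\|du\|_D^2$, so $u$ is constant.

Finally, $H^1(D;\R)=0$, so the two conditions on $\alpha$ imply $\|\alpha\|_D\leq C\|d\alpha\|_D$. As $d\alpha=\iota^*F_A-\alpha\wedge\alpha$, we get $\|\alpha\|_D\leq C\|F_A\|_K+C\delta\|\alpha\|_D$, and the last term can be absorbed.
\end{proof}

\subsection{The energy inequality}

Let $A$ be $\delta$-small. Each element of the fibre $\g_{E,x}$ extends uniquely to a section of $\iota^*\g_E$ which is constant in a Coulomb trivialization and has the given value at $y$. In this way an element $\lambda\in H\otimes\g_{E,x}$ determines a $2$-form $\lambda_A$ on $D$ with values in $\iota^*\g_E$.

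\begin{defin}
The \textbf{relaxing form} of $(A,\lambda)$ is $T_A\lambda=\iota_*\lambda_A$. The \textbf{relaxed equation} is
\[ F_A^+=(T_A\lambda)^+. \]
\end{defin}

The form $T_A\lambda$ takes values in $\g_E$ and is supported in the interior of $K$. It is linear in $\lambda$ and gauge equivariant, and it depends smoothly on $A$ as a form of class $L^6_2$.

\begin{lem}\label{lem:T}
There are constants $\rho_0<1$ and $C$ such that for all sufficiently small $\delta$, all $\delta$-small $A$ and all $\lambda$, the form $T=T_A\lambda$ satisfies
\begin{enumerate}
\item $\|T^-\|_K\leq\rho_0\|T^+\|_K$ and $|\lambda|\leq C\|T^+\|_K$,
\item $\sup(|T|+|\nabla_AT|)\leq C|\lambda|$,
\item $\left|\int_K\langle F_A\wedge T\rangle\right|\leq C\delta\,|\lambda|\,\|F_A\|_K$.
\end{enumerate}
\end{lem}

\begin{proof}
In a Coulomb trivialization, $\lambda_A$ is a triple of elements of $H$ and $\nabla_A\lambda_A=\nabla\lambda_A+[\alpha,\lambda_A]$. This gives (2).

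In the trivialization over $K$ which witnesses smallness, $\lambda$ becomes a triple $(\tau_1,\tau_2,\tau_3)$ of elements of $H$. By Lemma \ref{lem:coulomb}, $T$ differs from $(\omega_{\tau_1},\omega_{\tau_2},\omega_{\tau_3})$ by at most $C\delta|\lambda|$ in the uniform norm. The space $H$ is finite-dimensional, so (\ref{eq:positive}) gives a constant $c>0$ such that for small $\delta$
\[ \|T^+\|_K^2-\|T^-\|_K^2=\int_K\langle T\wedge T\rangle\geq c|\lambda|^2. \]
Together with $\|T^+\|_K\leq C|\lambda|$, this gives (1).

For (3) we compute on $D$. The form $\lambda_A$ is closed in the Coulomb trivialization and has compact support in the interior, so
\[ \int_K\langle F_A\wedge T\rangle=\int_D\langle(d\alpha+\alpha\wedge\alpha)\wedge\lambda_A\rangle=\int_D\langle(\alpha\wedge\alpha)\wedge\lambda_A\rangle. \]
The last integral is at most $C|\lambda|\,\|\alpha\|_D^2$ in absolute value. Bound one factor $\|\alpha\|_D$ by $C\delta$ and the other by (\ref{eq:linear}).
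\end{proof}

\begin{prop}[Local energy inequality]\label{prop:local}
There are constants $\rho\in[\rho_0,1)$ and $C_1$ such that for all sufficiently small $\delta$, every $\delta$-small solution of the relaxed equation satisfies $|\lambda|\leq C_1\|F_A\|_K$ and
\begin{equation}\label{eq:controlled}
\|F_A^+\|_K\leq\rho\|F_A^-\|_K,\qquad \sup_K\left(|F_A^+|+|\nabla_AF_A^+|\right)\leq C_1\|F_A\|_K.
\end{equation}
\end{prop}

\begin{proof}
Since $F_A^+=T^+$, the bound on $\lambda$ and the second inequality follow from parts (1) and (2) of Lemma \ref{lem:T}. For the first inequality, we have
\[ \|T^+\|_K^2=\langle F_A^+,T^+\rangle_K=\langle F_A^-,T^-\rangle_K+\int_K\langle F_A\wedge T\rangle. \]
By parts (1) and (3), the right hand side is at most $\|T^+\|_K\left(\rho_0\|F_A^-\|_K+C\delta\|F_A\|_K\right)$. Hence
\[ (1-C\delta)\|F_A^+\|_K\leq(\rho_0+C\delta)\|F_A^-\|_K, \]
and we can take $\rho=(1+\rho_0)/2$ once $\delta$ is small.
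\end{proof}

We now fix $\delta$ so that the preceding results hold. We also take it small enough that every $\delta$-small connection satisfies
\begin{equation}\label{eq:periods}
\|F_A\|_K\,\|\sigma_i\|_K<2\pi\quad\text{for all }i.
\end{equation}

\subsection{Connections of small energy}

The relaxed equation is only defined for small connections. To keep solutions away from the edge of its domain, we show that small energy implies smallness. We begin with a routine variant of Uhlenbeck's compactness theorem.

\begin{lem}\label{lem:U}
There is a universal $\varepsilon_0>0$ with the following property. Let $A_i$ be connections over an oriented Riemannian $4$-orbifold with isolated singularities, with $|F_{A_i}^+|$ and $|\nabla_{A_i}F_{A_i}^+|$ uniformly bounded. Suppose every point has a uniformizing chart in which the energy of $A_i$ is at most $\varepsilon_0$ for all large $i$. Then a subsequence converges in $L^6_1$ on compact sets, after bundle isomorphisms.
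\end{lem}

\begin{proof}
Use Uhlenbeck's trivialization on a small ball. At a singular point, its uniqueness shows that the local group acts in it by constants. The connection form satisfies
\[ d^*\alpha=0,\qquad d^+\alpha+(\alpha\wedge\alpha)^+=F^+, \]
and it is small in $L^4$. We now apply interior elliptic estimates, shrinking the ball at each step.

Multiplication $L^4\times L^3_1\to L^3$ is bounded, so the quadratic term can be absorbed, and $\alpha$ is bounded in $L^3_1\subseteq L^{12}$. Then $\alpha\wedge\alpha$ is bounded in $L^6$, so $\alpha$ is bounded in $L^6_1\subseteq C^0$. It follows that $F^+$ and $\alpha\wedge\alpha$ are bounded in $L^6_1$ in this trivialization, and so $\alpha$ is bounded in $L^6_2$.

By Rellich's theorem a subsequence converges in $L^6_1$ on each small ball. The transition functions then subconverge in $L^6_2$, and the local gauges are patched as in \cite[\S3]{Uhl} or \cite[\S4.4.2]{DK}.
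\end{proof}

\begin{cor}\label{cor:small}
There is $\varepsilon>0$ such that every connection over $O$ with energy at most $\varepsilon$ and with $|F_A^+|+|\nabla_AF_A^+|\leq1$ is $\delta/2$-small.
\end{cor}

\begin{proof}
Otherwise there is a sequence of counterexamples whose energy tends to zero. By Lemma \ref{lem:U}, a subsequence converges on compact sets to a flat connection on $O$. The limit is trivial, since $O$ is simply connected. So the connections in the subsequence are eventually $\delta/2$-small, a contradiction.
\end{proof}

\section{Instantons of small energy}

In this chapter we prove Theorem A. Assuming that it fails, we construct a compact one-dimensional moduli space with an odd number of boundary points. This outline is that of Fintushel and Stern \cite{FS}. Our task is to verify each step for the relaxed equation.

\begin{thm}\label{thm:blocks}
For every finite set of blocks $\cP$ there is a number $a_0$ such that no admissible sphere $\Sigma(a_1,a_2,a_3)$ with $a_1a_2a_3\geq a_0$ is the boundary of a $\cP$-smooth $\Z/2$-homology ball.
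\end{thm}

The last sentence of Theorem A follows, since each of these spheres bounds a contractible topological manifold.

\subsection{The moduli space}

Take the finite list of cores from Proposition \ref{prop:stabilize} and carry out Chapter 2 for each of them. As the list is finite, we can choose $\delta$, $\rho$, $C_1$ and $\varepsilon\leq\varepsilon_0$ which work for all of its members. Put $\gamma=(1-\rho^2)/(1+\rho^2)$, and choose $a_0$ so that
\begin{equation}\label{eq:a0}
\frac{4\pi^2}{\gamma a_0}\leq\min\left(\varepsilon,\,C_1^{-2}\right).
\end{equation}
This number depends only on $\cP$.

Suppose that an admissible $\Sigma$ with $a\geq a_0$ bounds a $\cP$-smooth $\Z/2$-homology ball $W$. Orient $W$ so that it can be glued to the mapping cylinder $Z$. Let $V$ be given by Proposition \ref{prop:stabilize}, and put
\[ X=Z\cup_\Sigma V,\qquad E=L_0\oplus\R. \]
Extend the metric of $V$ to an orbifold metric on $X$. We write $K_j$, $H_j$, $x_j$ and $T^j$ for the data of Chapter 2 on the copy $O_j$.

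Let $X^\circ$ be the nonsingular part of $X$. Since $\Sigma$ is a homology sphere, $H_1(X^\circ;\Z)\cong H_1(W;\Z)$ is finite of odd order. Moreover, $H^2(X;\R)$ is the orthogonal sum of $\R e_0$ and of the classes supported in the $O_j$. In particular,
\[ p_1(E)=-1/a,\qquad b_1(X)=0,\qquad b^+(X)=\sum_j\dim H_j. \]

Let $\mathcal{U}$ be the open set of connections on $E$ which are $\delta$-small on every $O_j$, and let $\Lambda=\bigoplus_jH_j\otimes\g_{E,x_j}$. The group $\mathcal{G}$ of all automorphisms of the $SO(3)$-bundle $E$ acts on $\mathcal{U}\times\Lambda$. The map
\[ \Psi(A,\lambda)=F_A^+-\sum_j(T_A^j\lambda_j)^+ \]
is smooth and equivariant, with values in self-dual forms of class $L^6$.

\begin{defin}
The \textbf{relaxed moduli space} is $\mathcal{M}=\Psi^{-1}(0)/\mathcal{G}$.
\end{defin}

\begin{lem}\label{lem:index}
At every point, the operator $(\alpha,\mu)\mapsto(d_A^*\alpha,\,d\Psi(\alpha,\mu))$ is Fredholm of index one.
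\end{lem}

\begin{proof}
The derivative of the relaxing terms takes values in $L^6_2$, which embeds compactly in $L^6$. The index is therefore that of $d_A^*\oplus d_A^+$, increased by $\dim\Lambda=3b^+(V)$. This equals $2\beta-3=1$.
\end{proof}

\subsection{Compactness}

We say that a connection on $E$ is \textbf{controlled} if it is anti-self-dual outside $\bigcup_jK_j$ and satisfies (\ref{eq:controlled}) on every $K_j$. By Proposition \ref{prop:local}, the connection in any zero of $\Psi$ is controlled. The next lemma is where the number of blocks drops out.

\begin{lem}[Global energy inequality]\label{lem:global}
A controlled connection has energy at most $4\pi^2/a$ over $X\setminus\bigcup_jK_j$, and energy at most $4\pi^2/(\gamma a)$ over $X$. It is $\delta/2$-small on every $O_j$.
\end{lem}

\begin{proof}
The first inequality in (\ref{eq:controlled}) is equivalent to
\[ \|F_A^-\|^2_{K_j}-\|F_A^+\|^2_{K_j}\geq\gamma\|F_A\|^2_{K_j}. \]
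The sets $K_j$ are disjoint, so (\ref{eq:CW}) gives
\[ \frac{4\pi^2}{a}\geq\|F_A\|^2_{X\setminus\bigcup K_j}+\gamma\sum_j\|F_A\|^2_{K_j}. \]
Both energy bounds follow. By (\ref{eq:a0}), the energy over $O_j$ is at most $\varepsilon$, and the second inequality in (\ref{eq:controlled}) gives $|F_A^+|+|\nabla_AF_A^+|\leq1$. Now apply Corollary \ref{cor:small}.
\end{proof}

\begin{prop}\label{prop:compact}
The space $\mathcal{M}$ is compact.
\end{prop}

\begin{proof}
Let $(A_i,\lambda_i)$ be zeros of $\Psi$. The $\lambda_i$ are bounded, as are $F_{A_i}^+$ and its covariant derivative. Over each $O_j$ the energy is at most $\varepsilon_0$.

Outside $\bigcup K_j$ the connections are anti-self-dual. Their energy in a uniformizing chart contained in this region is at most $\max(a_1,a_2,a_3)\cdot4\pi^2/a$, which is less than $16\pi^2$. Hence, after passing to a subsequence, the energy densities converge there without point masses.

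Lemma \ref{lem:U} therefore applies on all of $X$. After gauge transformations, a further subsequence converges to a pair $(A,\lambda)$, with $A$ a connection on $E$.

It remains to see that $A\in\mathcal{U}$. Each $A_i$ is $\delta/2$-small on $O_j$. The trivializations over $K_j$ which witness this are bounded in $L^6_2$, because the $A_i$ are bounded in $L^6_1$. So in these trivializations $A-A_i$ tends to zero in $L^6_1(K_j)$, and $A$ is $\delta$-small. By continuity, $\Psi(A,\lambda)=0$.
\end{proof}

\subsection{Reducible solutions}

Let $\Omega$ be the space of real forms $\sum_j\omega_{\tau_j}$ with $\tau_j\in H_j$. It maps isomorphically to a maximal positive definite subspace of $H^2(X;\R)$. If $\mathcal{H}^-$ denotes the space of anti-self-dual harmonic forms, it follows that
\begin{equation}\label{eq:split}
H^2(X;\R)=\mathcal{H}^-\oplus\Omega.
\end{equation}

\begin{prop}\label{prop:reducible}
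The stabilizer of a zero of $\Psi$ is trivial or isomorphic to $SO(2)$. The number of points of $\mathcal{M}$ with stabilizer $SO(2)$ is the order of $H_1(W;\Z)$, and so is odd. At each of them, the derivative of $\Psi$ along the slice $\ker d_A^*\times\Lambda$ restricts to an isomorphism between the subspaces fixed by $SO(2)$.
\end{prop}

\begin{proof}
Let $(A,\lambda)$ be a zero, and suppose $A$ is preserved by a nontrivial gauge transformation. Its rotation axes form a parallel real line bundle over $X^\circ$, which is trivial because $H^1(X^\circ;\Z/2)=0$. So $\g_E\cong E$ has a parallel unit section $v$, and $E=L\oplus\R v$ with $F_A=f\,v$. Here $f$ is a closed real form representing $2\pi e(L)$. It is nonzero since $p_1(E)\neq0$, so the stabilizer of $A$ is the circle $\exp(tv)$.

By Lemma \ref{lem:T}(1), $\lambda$ is determined by $A$, so it is fixed by this circle. Thus $\lambda_j=\tau_j\otimes v(x_j)$ for some $\tau_j\in H_j$. The circle takes a Coulomb trivialization to one with the same connection form. By uniqueness it acts by constants, so $v$ is constant in every Coulomb trivialization. Therefore $T_A^j\lambda_j=\omega_{\tau_j}v$, and the equation becomes
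\begin{equation}\label{eq:abelian}
f^+=\omega^+,\qquad\omega=\sum_j\omega_{\tau_j}\in\Omega.
\end{equation}
This says that $f-\omega\in\mathcal{H}^-$. By (\ref{eq:split}), for each orbifold $SO(2)$-bundle $L$ there is exactly one solution $(f,\omega)$ with $[f]=2\pi e(L)$. As $b_1(X)=0$, the form $f$ determines a connection on $L$ up to gauge.

We now determine which $L$ occur. Orbifold $SO(2)$-bundles are classified by their Euler classes in $H^2(X^\circ;\Z)$. If $A\in\mathcal{U}$, then for each of the forms $\sigma_i$ on each $O_j$, the number $\frac1{2\pi}\int f\wedge\sigma_i$ is an integer of absolute value less than one, by (\ref{eq:periods}). So it vanishes, and $e(L)$ is rationally a multiple of $e_0$. Since $e(L)^2=p_1(E)=e_0^2$, the multiple is $\pm1$. Changing the sign of $v$ if necessary, we get $e(L)=e_0+t$ for a torsion class $t$. This class is an invariant of the gauge orbit, and it determines the orbit.

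Conversely, let $t$ be a torsion class and let $e(L)=e_0+t$. The class $t$ has odd order and comes from $H^2(V,\partial V;\Z)$. The corresponding bundle $L_t\oplus\R$ over $V/\partial V$ has $w_2=0$ and $p_1=0$, so it is trivial by \cite{DW}. Hence $L\oplus\R\cong E$.

Let $(f,\omega)$ solve (\ref{eq:abelian}) for $L$, and let $A$ be the resulting connection on $E$. We must check that $A\in\mathcal{U}$. The class $e_0$ is orthogonal to the classes supported in $O_j$, so $\int f\wedge\omega_{\tau_j}=0$. Apply Lemma \ref{lem:T}(1) to the trivial connection to get
\[ \|f^+\|_{K_j}^2=\langle f^+,\omega_{\tau_j}^+\rangle_{K_j}=\langle f^-,\omega_{\tau_j}^-\rangle_{K_j}\leq\rho_0\|f^-\|_{K_j}\|f^+\|_{K_j}. \]
This is the first inequality in (\ref{eq:controlled}). The second follows from parts (1) and (2) of the same lemma, again for the trivial connection. So $A$ is controlled, and $A\in\mathcal{U}$ by Lemma \ref{lem:global}. Thus the reducible points correspond bijectively to the torsion subgroup of $H^2(X^\circ;\Z)$, which has the same order as $H_1(W;\Z)$.

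Finally, by (\ref{eq:abelian}) the map $\Psi$ is affine on the fixed part of the slice, with linear part
\[ (\alpha,\omega')\longmapsto d^+\alpha-\omega'^+,\qquad d^*\alpha=0,\quad\omega'\in\Omega. \]
As $b_1(X)=0$, the operator $d^+$ maps coclosed $1$-forms isomorphically onto the orthogonal complement of the self-dual harmonic forms. By (\ref{eq:split}), $\Omega$ projects isomorphically onto the self-dual harmonic forms. So the linear part is an isomorphism.
\end{proof}

\subsection{Proof of the theorem on blocks}

We now perturb $\mathcal{M}$ to a manifold. We use the abstract perturbations of \cite{Don} and \cite[\S4.3.6]{DK}, which need only the Fredholm property and compactness. Smooth invariant cut-off functions exist on slices, because the sixth power of the $L^6_1$-norm is smooth.

\begin{proof}[Proof of Theorem \ref{thm:blocks}]
Suppose that $W$ exists, and construct $\mathcal{M}$ as above.

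Let $z$ be a reducible zero. The restriction of $\Psi$ to the slice at $z$ is an $SO(2)$-equivariant Fredholm map. Its index is two, by Lemma \ref{lem:index} and because the stabilizer is one-dimensional. The slice and the target each split into a fixed part and a complex part, on which $SO(2)$ acts by scalar multiplication. By Proposition \ref{prop:reducible}, the derivative is an isomorphism on the fixed parts. On the complex parts it is therefore complex linear of complex index one.

Choose a complex linear map $Q$ of finite rank between the complex parts whose sum with the derivative is surjective. Fredholm maps are locally proper, so there is an invariant cut-off function $\chi$, equal to one near $z$, supported in a small closed neighbourhood on which $\Psi$ is proper. Add $\chi Q$ to $\Psi$ on the slice and extend equivariantly.

The new zero set is still compact modulo $\mathcal{G}$, because $\chi Q$ has bounded finite-dimensional image. The reducible zeros are unchanged, because $Q$ vanishes on the fixed part. Near $z$, the implicit function theorem identifies the zero set in the slice equivariantly with a disc in $\mathbb{C}$. Its quotient by $SO(2)$ is a half-open interval with endpoint $z$. Do this at every reducible zero.

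Over the quotient of the irreducible configurations, which is a Banach manifold, the perturbed map is a Fredholm section of index one. Its irregular zeros form a compact set. Cover this set by finitely many slice neighbourhoods which avoid the reducibles and on whose closures the map is proper. In each of them choose finitely many smooth forms which span the cokernels, and multiply these by cut-off functions. Add to the section a small linear combination of the resulting terms. The added term is a compact map, so the zero set remains compact. By Sard's theorem, for a generic combination all zeros are regular.

The zero set is now a compact one-dimensional manifold whose boundary consists of the reducible points. By Proposition \ref{prop:reducible} their number is odd, which is impossible.
\end{proof}

\subsection{Topologically slice knots}

A pattern $P$ is called \textbf{smoothly slice} if its value on the unknot is a smoothly slice knot. Satellite operations with such patterns preserve topological sliceness. The pretzel knots
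\[ J(k)=P(-2k-1,\,4k+1,\,4k+3),\qquad k\geq1, \]
have Alexander polynomial one, so they are topologically slice \cite[\S11.7]{FQ}. The double branched cover of $J(k)$ is the admissible sphere $\Sigma(2k+1,4k+1,4k+3)$, up to orientation, see \cite{FS,End}.

\begin{thm}\label{thm:knots}
Let $J_1,\dots,J_r$ be topologically slice knots. Let $\mathcal{S}$ be the smallest class of knots which contains them and the unknot, and which is closed under smooth concordance, mirror images, reversals, connected sums and satellite operations with smoothly slice patterns. Then $J(k)\notin\mathcal{S}$ for all sufficiently large $k$.
\end{thm}

\begin{proof}
Let $Y_i$ be the exterior of a locally flat slice disc for $J_i$. Call a knot \emph{good} if it bounds a disc $\Delta$ in an integral homology ball $B$ with boundary $S^3$, such that $(B,\Delta)$ is a smooth pair outside finitely many disjoint copies of the $Y_i$ in the interior of $B\setminus\Delta$.

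The unknot is good. So is $J_i$, since the complement of a shrunken copy of $Y_i$ in the $4$-ball is the union of a collar and a tubular neighbourhood of the disc. Goodness is preserved by smooth concordance, mirror images, reversals and connected sums.

For satellites, let $J$ be good, with pair $(B,\Delta)$. Let $B_0$ be the exterior of a thin tubular neighbourhood of $\Delta$. It is a homology circle, and its boundary contains the solid torus $\Delta\times S^1$. Take a smooth disc $\Delta'\subseteq B^4$ bounded by the value of the pattern $P$ on the unknot. Glue $B_0$ to $B^4$ by identifying $\Delta\times S^1$ with a neighbourhood of the axis of the pattern, with zero framing. The result is a homology ball with boundary $S^3$, in which $\Delta'$ is bounded by $P(J)$. So $P(J)$ is good, and hence all knots in $\mathcal{S}$ are good.

Let $\cP$ consist of the $Y_i$ and their connected double covers. For a good knot, the double cover of $B$ branched along $\Delta$ is a $\Z/2$-homology ball \cite[Lemma 2]{CG}. It is $\cP$-smooth, and its boundary is the double branched cover of the knot. By Theorem \ref{thm:blocks}, $J(k)$ is not good for large $k$.
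\end{proof}

\section{The Cobordism Hypothesis for topological manifolds}

In this chapter we prove Theorem C. We write the topological bordism category as a filtered colimit indexed by finite sets of blocks, and use Theorem \ref{thm:blocks} to show that every stage misses a $4$-morphism. Throughout, $n\geq4$.

\subsection{The topological bordism category}

One constructs the bordism category as in \cite[\S2.2]{Lur} or \cite{CS}, with topological manifolds in place of smooth ones. A framing of a $k$-manifold is a trivialization of the sum of its tangent microbundle with $\R^{n-k}$. This gives a symmetric monoidal $n$-fold Segal space $\PBord$, whose completion is $\Bord_n^{Top}$. The details of the construction vary between authors. We use only the following features, which are common to all versions.

\begin{enumerate}
\item For $k\leq n$, a $k$-morphism is a framed compact $k$-manifold whose boundary consists of its source, its target and cylindrical side faces. Every framed compact $k$-manifold gives a morphism from the empty manifold to its boundary.
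\item A multisimplex is a grid of composable bordisms. Composition is gluing along faces, identities are products with an interval, and the tensor product is disjoint union.
\item Morphisms joined by a path have underlying manifolds which are homeomorphic, compatibly with their faces.
\end{enumerate}

We also recall that completion is a left adjoint which preserves finite products. The map from an $n$-fold Segal space to its completion is essentially surjective, and induces the completion on objects of morphisms, see \cite{Hau}. In particular, every morphism of the completion is equivalent to a morphism of the original Segal space.

\begin{defin}
Let $\PBord^{\cP}\subseteq\PBord$ consist of those multisimplices from which the simplicial operators produce only $4$-morphisms with $\cP$-smooth underlying manifold. Let $\Bord^{\cP}$ be its completion.
\end{defin}

\begin{lem}\label{lem:colimit}
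The subspace $\PBord^{\cP}$ is a symmetric monoidal $n$-fold Segal space. It contains all morphisms of dimension at most three, and the image of the smooth framed bordism category. Moreover,
\[ \Bord_n^{Top}\simeq\operatorname*{colim}_{\cP}\Bord^{\cP}, \]
where $\cP$ runs over finite sets of homeomorphism types.
\end{lem}

\begin{proof}
By (3), the condition selects a union of path components in each multidegree, and by definition it is stable under simplicial operators. A $4$-morphism extracted from a grid is glued from $4$-morphisms extracted from the elementary cells of the grid. So by Lemma \ref{lem:gluing}, a grid satisfies the condition exactly when its elementary cells do. This is the Segal condition. The same lemma gives closure under tensor products, and shows that identity $4$-morphisms are $\cP$-smooth. Smooth $4$-manifolds are $\cP$-smooth for every $\cP$.

Apart from products with an interval, a grid produces only finitely many homeomorphism types of $4$-morphisms. If $\cP$ contains these, the grid lies in $\PBord^{\cP}$. So $\PBord$ is the filtered union of the $\PBord^{\cP}$, and completion preserves this colimit.
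\end{proof}

Completion identifies morphisms which differ by invertible bordisms. We need to know that these do not change homotopy types.

\begin{lem}\label{lem:hcob}
If $V\colon M\to M'$ is an invertible $k$-morphism of $\PBord$, with $k\leq n$, then the inclusions of $M$ and $M'$ into $V$ are homotopy equivalences. Equivalent parallel $k$-morphisms are homotopy equivalent, compatibly with the inclusions of their source and target.
\end{lem}

\begin{proof}
We argue by downward induction on $k$. The second statement holds for $k=n$ by (3). For $k<n$ it follows from the first statement for $k+1$, since side faces are cylinders. It remains to deduce the first statement from the second, for the same $k$.

Let $V'$ be an inverse of $V$. By the second statement, the inclusions of both ends into $V\cup_{M'}V'$ and into $V'\cup_MV$ are homotopy equivalences. Consider the inclusions
\[ M\to V\to V\cup_{M'}V'\to V\cup_{M'}V'\cup_MV. \]
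The composite of the first two is a homotopy equivalence. So is the composite of the last two, since it is a pushout of the cofibration $M'\to V'\cup_MV$. By the two-out-of-six property, $M\to V$ is a homotopy equivalence. The argument for $M'$ is symmetric.
\end{proof}

\subsection{Nonexistence of a finite presentation}

For a symmetric monoidal $(\infty,n)$-category $\mathbb{M}$, let $\Omega^3\mathbb{M}$ be obtained by passing three times to endomorphisms of the unit. The objects of $\Omega^3\Bord_n^{Top}$ are closed framed $3$-manifolds, and its morphisms are $4$-dimensional bordisms.

\begin{prop}\label{prop:missing}
For every finite $\cP$, some morphism of $\Omega^3\Bord_n^{Top}$ is not equivalent, as an arrow, to the image of any morphism of $\Omega^3\Bord^{\cP}$.
\end{prop}

\begin{proof}
Take $\Sigma=\Sigma(2,3,6m-1)$ with $m\geq2$ so large that Theorem \ref{thm:blocks} applies. Let $W$ be a contractible topological manifold with boundary $\Sigma$. It has a framing, so it defines a morphism $\emptyset\to\Sigma$.

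Suppose that this arrow is equivalent to one in the image. Then there is a $\cP$-smooth bordism $W'\colon M_0\to M_1$ between closed $3$-manifolds, together with invertible bordisms $V_0\colon\emptyset\to M_0$ and $V_1\colon\Sigma\to M_1$, such that $W'\circ V_0$ is equivalent to $V_1\circ W$.

By Lemma \ref{lem:hcob}, $V_0$ and $M_0$ are empty, $M_1$ is homotopy equivalent to $\Sigma$, and $W'$ is contractible. Since $m\geq2$, the manifold $\Sigma$ is an aspherical Seifert fibre space. The Poincar\'e conjecture \cite{MT} shows that $M_1$ is irreducible. Scott's theorem \cite{Sco} says that a closed orientable irreducible $3$-manifold with the fundamental group of such a Seifert fibre space is homeomorphic to it. So $W'$ is a contractible $\cP$-smooth manifold with boundary $\Sigma$, contradicting Theorem \ref{thm:blocks}.
\end{proof}

To \textbf{attach a cell} to a symmetric monoidal $(\infty,n)$-category is to take a pushout which freely adjoins an object, or a morphism of any dimension with prescribed source and target. Morphisms of dimension greater than $n$ are invertible, so this includes imposing a relation. A \textbf{finite presentation} is a sequence of finitely many cell attachments, starting from the trivial category.

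\begin{thm}\label{thm:CH}
Let $n\geq4$.
\begin{enumerate}
\item If $\mathbb{F}$ has a finite presentation, then no symmetric monoidal functor $\mathbb{F}\to\Bord_n^{Top}$ is essentially surjective on $4$-morphisms.
\item The same holds if $\mathbb{F}$ is obtained from the smooth framed bordism category by attaching finitely many cells, and the functor extends the forgetful one.
\item The functor $\operatorname{Map}^\otimes(\Bord_n^{Top},-)$ does not preserve filtered colimits.
\end{enumerate}
In particular, $\Bord_n^{Top}$ has no finite presentation, either absolutely or relative to the smooth framed bordism category.
\end{thm}

\begin{proof}
Free symmetric monoidal categories on cells and on their boundaries are compact objects. So in case (1), Lemma \ref{lem:colimit} shows that the functor factors through some $\Bord^{\cP}$ with $\cP$ finite. In case (2), the smooth bordism category maps to $\Bord^{\emptyset}$, and the finitely many remaining cells again lift to some $\Bord^{\cP}$. In both cases the functor misses the $4$-morphism of Proposition \ref{prop:missing}.

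If the functor in (3) preserved the colimit of Lemma \ref{lem:colimit}, the identity of $\Bord_n^{Top}$ would factor through some $\Bord^{\cP}$. This again contradicts Proposition \ref{prop:missing}.
\end{proof}

\begin{rem}
The framing was used only to make $W$ into a morphism. Since $W$ is contractible, the proof applies to any nonempty tangential structure, and in particular to oriented and to unoriented topological manifolds.
\end{rem}

\begin{rem}
For $n=4$ the missing morphism $W\colon\emptyset\to\Sigma$ has top dimension, and its source and target belong to every $\Bord^{\cP}$. It therefore remains missing after any enlargement of $\Bord^{\cP}$ which leaves the spaces of $4$-morphisms between existing cells unchanged, such as the splitting of idempotents. For $n\geq5$ we make no claim about such enlargements.
\end{rem}

\subsection{Future directions}

We close with three questions which our method does not answer.

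\emph{Closed manifolds.} Is there a finite set $\cP$ such that every closed topological $4$-manifold is $\cP$-smooth? Our argument needs a bundle whose Pontryagin number is small and nonzero. On a closed manifold this number is an integer, so the boundary $\Sigma$ is essential to the proof.

\emph{Point singularities.} Every connected compact topological $4$-manifold is smoothable away from a point \cite[\S8.2]{FQ}. Are finitely many germs of singular points enough, if each may be repeated? Theorem A does not exclude this. A single germ gives an infinite sequence of ever smaller blocks, and the constant $a_0$ may grow along the sequence.

\emph{Relations.} Theorem C locates the failure of finiteness in the generators. One can ask in the same spirit whether homeomorphism of smooth $4$-dimensional bordisms is generated by finitely many local moves, such as twists along a finite list of corks. Instantons of small energy are nearly trivial on each member of such a list, which suggests that the answer is negative.

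\end{document}
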